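\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\title{Finite time pinch-off of embedded spheres under the surface diffusion flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth embedded sphere in $\R^3$ moving by surface diffusion can pinch off in finite time. The solution is rotationally symmetric and stays embedded until the singular time. Its singularity is of type II and is modelled on the catenoid. The initial surface has almost constant positive mean curvature and Willmore energy less than $8\pi$.
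\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_t$ be a family of closed immersed surfaces in $\R^3$, with position vector $X$, unit normal $\nu$, second fundamental form $A$ and mean curvature $H$. Our convention is that $H=2$ on the unit sphere with its outer normal. The family moves by \emph{surface diffusion} if
\begin{equation}\label{eq-flow}
\frac{\partial X}{\partial t}=V\nu,\qquad V=\Delta H.
\end{equation}
This fourth order equation is due to Mullins \cite{Mu}. It preserves the enclosed volume and decreases the area:
\begin{equation}\label{eq-area}
\frac{d}{dt}|\Sigma_t|=-D,\qquad D=\int_{\Sigma_t}|\nabla H|^2 .
\end{equation}

Escher, Mayer and Simonett \cite{EMS} proved short time existence and the stability of round spheres. Wheeler \cite{W1} proved convergence to a round sphere when the Willmore energy $\frac14\int H^2$ is close to $4\pi$. A solution can also cross itself while remaining smooth \cite{GI,MS}, and certain immersed plane curves are known to become singular \cite{Ch}.

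It has been expected since the computations of Nichols and Mullins \cite{NM} that a neck can shrink to a point in finite time. Bernoff, Bertozzi and Witelski \cite{BBW} described a self-similar pinch-off by numerical and formal methods, and LeCrone and Simonett \cite{LS} proved the instability of thin cylinders. We know of no earlier proof that a closed embedded surface pinches off. The barriers which give neckpinches in the mean curvature flow are unavailable, because \eqref{eq-flow} has no comparison principle.

Let $T<\infty$ be the maximal time of a solution. We call the singularity \emph{type I} if $(T-t)^{1/4}\max|A|$ is bounded, and \emph{type II} otherwise. We prove the following.

\begin{thm}\label{thm-main}
For every $\kappa>0$ there is a smooth embedded sphere of revolution $\Sigma_0\subset\R^3$, symmetric about a plane orthogonal to its axis, with
\[
|H-2|<\kappa\qquad\text{and}\qquad \frac14\int_{\Sigma_0}H^2<8\pi,
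\]
whose maximal smooth evolution $\Sigma_t$, $0\le t<T$, under \eqref{eq-flow} has the following properties.
\begin{itemize}
\item[(i)] $T<\kappa$.
\item[(ii)] For every $t<T$ the surface $\Sigma_t$ is embedded and $\int_{\Sigma_t}|\nabla H|^2<\kappa$.
\item[(iii)] The radius $a(t)$ of the circle in which $\Sigma_t$ meets the plane of symmetry satisfies
\[
a(t)\le \frac{C\sqrt{T-t}}{|\log(T-t)|}.
\]
With the origin at the center of this circle, $a(t)^{-1}\Sigma_t$ converges to a catenoid in $C^2_{\rm loc}$ as $t\to T$.
\end{itemize}
\end{thm}

Giga conjectured that a closed plane curve which stays embedded under \eqref{eq-flow} exists for all time (see \cite{W2}). For the Willmore flow, Kuwert and Sch\"atzle \cite{KS} showed that spheres of energy at most $8\pi$ exist for all time and become round. Neither statement carries over to surfaces moving by \eqref{eq-flow}. Indeed, since $\max|A|\ge1/a(t)$, Theorem \ref{thm-main} has the following consequence.

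\begin{cor}
A solution of \eqref{eq-flow} that starts from a mean convex sphere of Willmore energy less than $8\pi$, and is embedded as long as it exists, can develop a type II singularity in finite time.
\end{cor}

Our solution is found by shooting, and we expect it to be unstable. We do not construct the self-similar pinch-off of \cite{BBW}, and we do not decide whether a convex surface can become singular.

The initial surface consists of two nearly round spheres joined by a small catenoid. The spheres are perturbed so that they are about to collide. As long as $D$ is small the neck remains a catenoid, and it must shrink as the gap closes. The difficulty is that the catenoid is unstable on the very short time scale $a^4$. We show that the functional $I=D'-KD$, for a suitable constant $K$, can cross zero only upwards, and that a sign can be attached to each crossing. Wa\.zewski's principle \cite{Wa} then gives a solution on which $I$ stays negative.

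The crossing property is a form of logarithmic convexity, as in Agmon and Nirenberg \cite{AN}. Its main term comes from the decrease of the quadratic form of the linearized operator along the linearized flow, a device used for the curve shortening flow in \cite{DHS}. Vel\'azquez \cite{Ve} used topological shooting to produce singularities of the mean curvature flow modelled on a minimal surface. Catenoidal necks also occur in Blatt's example \cite{Bl} for the Willmore flow, which becomes singular in finite or infinite time.

Section \ref{sec-neck} describes surfaces with a thin neck and small $D$. Section \ref{sec-lyap} treats the functional $I$, and section \ref{sec-motion} compares the motion near the neck with the biharmonic heat equation. The singular solution is constructed in section \ref{sec-sing}. In section \ref{sec-emb} we prove that it stays embedded and obtain the rate.

\section{Surfaces with a thin neck}\label{sec-neck}

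Write points of $\R^3$ as $(x,y)\in\R\times\R^2$ and put $r=|y|$. A \emph{symmetric sphere} is a smooth immersion of $S^2$ which is equivariant under $x\mapsto-x$ and under the orthogonal maps of $y$. All functions on it will have the same symmetries. The image of the equator is the \emph{waist}, and its radius is $a$.

We parametrize the profile of one half by arclength $s$, from the waist to a pole:
\[
x_s=\cos\theta,\qquad r_s=\sin\theta,\qquad (x,r,\theta)|_{s=0}=(0,a,0).
\]
For $\nu=(-\sin\theta,\cos\theta\,y/r)$ the principal curvatures are $k_1=-\theta_s$ and $k_2=\cos\theta/r$. The conformal coordinate $\tau=\int_0^s ds/r$, extended oddly to the other half, ranges over $\R$. We have $\int|\nabla f|^2=2\pi\int_\R f_\tau^2\,d\tau$ and
\begin{equation}\label{eq-ode}
(\log r)_\tau=\sin\theta,\qquad \theta_\tau=\cos\theta-rH,\qquad (r\cos\theta)_s=Hr\,r_s .
\end{equation}

Let $\|\cdot\|$ be the norm of $L^2(\Sigma)$. We denote by $\cN_\delta$ the set of symmetric spheres with
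\[
|\Sigma|\le9\pi,\qquad a\le\delta,\qquad \|H-2\|^2+\|\nabla H\|^2\le\delta^2 .
\]
The area bound gives $r\le3/2$. We set
\[
\lambda=\log(4/r),\qquad \Lambda=\log(1/a).
\]
Throughout, $\delta\le\delta_0$, where $\delta_0$ is a small absolute constant. Positive constants $c,C$, and those implicit in $O(\cdot)$, do not depend on $\delta$ or on the surface.

\begin{lem}\label{lem-shape}
Each half of $\Sigma\in\cN_\delta$ consists of three consecutive parts:
\begin{itemize}
\item the \emph{inner sheet}, on which $r$ increases from $a$ to $1/2$ and
\begin{equation}\label{eq-inner}
r\cos\theta=a+\int_a^rH\xi\,d\xi,\qquad \cos\theta=\frac ar+r+O(\delta);
\end{equation}
\item the \emph{belt}, on which $r\ge1/2$, and which is $O(\delta)$-close in $C^2$ to a translate of the zone $r\ge1/2$ of the unit sphere;
\item the \emph{cap}, on which $r$ decreases from $1/2$ to $0$ and
\begin{equation}\label{eq-cap}
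r\cos\theta=\int_0^rH\xi\,d\xi,\qquad \cos\theta=r+O(\delta).
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Integrating $(r^2(H-2)^2)_s$ from the pole gives $r|H-2|\le C\delta$. By \eqref{eq-ode}, as $\delta\to0$,
\begin{equation}\label{eq-cat}
\frac ra\to\cosh\tau,\qquad \theta\to\arctan(\sinh\tau)\qquad\text{in } C^1_{\rm loc}(\R).
\end{equation}
In particular $r$ increases from $a$ to $5a$. As long as $r$ increases, the last equation of \eqref{eq-ode} gives \eqref{eq-inner}. Hence $|\cos\theta|\le3/4$ while $5a\le r\le1/2$. So $r$ keeps increasing until it reaches $1/2$, where $\theta=\pi/3+O(\delta)$.

From there the equation $\theta_s=\cos\theta/r-2+O(\delta)$ shows that the profile follows a unit circle until $r$ returns to $1/2$. The same argument, started at the pole, gives a cap satisfying \eqref{eq-cap} and an adjacent belt.

Both belts are components of $\{r\ge1/2\}$, of area $2\sqrt3\pi+O(\delta)$. If they were different, $\Sigma$ would contain four belts, contrary to $|\Sigma|\le9\pi$.
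\end{proof}

It follows that the area of $\{r\le R\}$ is at most $CR^2$, so every power of $\lambda$ has bounded integral. On the inner sheets $a/r\le Ce^{-c|\tau|}$. Also $D>0$: if $H$ were constant, then $r\cos\theta=Hr^2/2$ everywhere, which fails at the waist.

\begin{lem}\label{lem-est}
Let $\Sigma\in\cN_\delta$, and let $f$ be a smooth function with mean $\bar f$. Then
\begin{gather}
|f-\bar f|\le C\sqrt\lambda\,\|\nabla f\|,\label{eq-log}\\
|\nabla f|\le C\|\Delta f\|,\qquad r^{-1}|\nabla f|+|\nabla^2f|\le C\sup|\Delta f| .\label{eq-grad}
\end{gather}
On the inner sheets,
\begin{gather}
|f(r)-f(r')|\le C\bigl(1+|\log(r/r')|\bigr)^{1/2}\|\nabla f\|,\label{eq-osc}\\
|A|\le\sqrt2\,a/r^2+C\sqrt\lambda .\label{eq-A}
\end{gather}
Elsewhere $|A|\le C\sqrt\lambda$. Finally, $|H-2|\le C\delta\sqrt\lambda$ and $\|A\|\le C$.
\end{lem}

\begin{proof}
The $\tau$-distance from a point to the belt is at most $C\lambda$. Between two points of an inner sheet it is at most $C(1+|\log(r/r')|)$. The Cauchy--Schwarz inequality therefore gives \eqref{eq-log} and \eqref{eq-osc}.

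For \eqref{eq-grad}, integrate $(rf_s)_s=r\Delta f$ from the waist, or from the pole if the point lies in the cap. The region of integration has area at most $Cr^2$.

The bound on $H$ follows from \eqref{eq-log}. Inserting it in \eqref{eq-inner} and \eqref{eq-cap} gives the bounds on $k_2$ and on $k_1=H-k_2$.
\end{proof}

Since $r|H|\le Cr\sqrt\lambda$, the convergence \eqref{eq-cat} holds along every sequence in $\cN_{\delta_0}$ with $a\to0$.

\section{The Lyapunov functional}\label{sec-lyap}

Let $A^\circ$ be the trace free part of $A$, and put
\[
W=\Delta V+|A|^2V,\qquad Q=\int\bigl(|\nabla V|^2-|A|^2V^2\bigr),\qquad Z=\int VA^\circ(\nabla H,\nabla H).
\]
If $d\mu$ is the area element, then under \eqref{eq-flow}
\begin{gather*}
\partial_t\,d\mu=HV\,d\mu,\qquad \partial_t(g^{ij}d\mu)=-2V(A^\circ)^{ij}d\mu,\\
\partial_tA^i_j=-\nabla^i\nabla_jV-V(A^2)^i_j,\qquad H_t=-W .
\end{gather*}
Hence $D'=-2Q-2Z$. For a constant $K$ to be chosen, we define
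\begin{equation}\label{eq-I}
I=D'-KD=-2Q-2Z-KD .
\end{equation}
We will also use
\[
b=\int_\R V\sech^2\tau\,d\tau,\qquad N^2=\|\nabla V\|^2+(V|_{\tau=0})^2,\qquad S=\|\nabla W\| .
\]
The next lemma says that $I\ge0$ only when the instability of the neck dominates.

\begin{lem}\label{lem-unstable}
There is an absolute constant $K$ such that, if $\delta_0$ is small, every $\Sigma\in\cN_{\delta_0}$ with $I\ge0$ satisfies
\[
b\ne0,\qquad N\le Ca^{-2}\sqrt D,\qquad N\le Ca^2S .
\]
\end{lem}

\begin{proof}
Since $V=\Delta H$ has mean zero, Lemma \ref{lem-est} and an integration by parts give
\begin{equation}\label{eq-V}
|V|\le C\sqrt\lambda\,N,\qquad |\nabla H|\le C\|V\|,\qquad \|V\|^2\le N\sqrt D .
\end{equation}
In particular $N>0$. Using $D\le1$ we obtain
\[
\int\lambda V^2+|Z|\le C\|V\|N+C\|V\|^3\le CD^{1/4}N^{3/2}.
\]
On the inner sheets $|A|^2\le3a^2r^{-4}+C\lambda$, and elsewhere $|A|^2\le C\lambda$. By Young's inequality we can therefore fix $K$ so that $I\ge0$ implies
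\begin{equation}\label{eq-neg}
\|\nabla V\|^2\le6\pi\int_{\rm inner}\frac{a^2}{r^2}V^2\,d\tau+\frac14N^2 .
\end{equation}

Suppose the lemma fails. Then there are $\Sigma_j\in\cN_{1/j}$ with $I\ge0$ for which one of the three conclusions fails with $C=j$. The functions $v_j=V/N$ satisfy $|v_j|\le1+|\tau|^{1/2}$. A subsequence converges locally uniformly to an even function $v$ with the same growth bound. By \eqref{eq-cat}, \eqref{eq-neg} and dominated convergence,
\begin{equation}\label{eq-lim}
2\pi\int v_\tau^2\,d\tau\le1-v(0)^2\le6\pi\int v^2\sech^2\tau\,d\tau+\frac14 .
\end{equation}

We claim that $\int v\sech^2\tau\,d\tau\ne0$. Otherwise, regard $v$ as a function on the round sphere with metric $\sech^2\tau\,(d\tau^2+d\varphi^2)$. It is orthogonal to the harmonics of degrees $0$ and $1$, so
\begin{equation}\label{eq-six}
\int v_\tau^2\,d\tau\ge6\int v^2\sech^2\tau\,d\tau .
\end{equation}
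Then \eqref{eq-lim} gives $1-v(0)^2\le\frac12$ and $\int v_\tau^2\le1/4\pi$. On the other hand,
\[
|v(0)|\le\frac12\int|v-v(0)|\sech^2\tau\,d\tau\le\Bigl(\int v_\tau^2\,d\tau\Bigr)^{1/2}.
\]
These inequalities are incompatible, which proves the claim. Thus $v\not\equiv0$, and $b\ne0$ for large $j$.

Next, $(r/a)^2v_j=H_{\tau\tau}/(a^2N)$. If $a^{-2}\sqrt D/N\to0$, the right side tends to zero in distributions. This forces $v\equiv0$, a contradiction.

Finally, suppose that $a^2S/N\to0$. The functions $w_j=a^2W/N$ satisfy
\[
(r/a)^2w_j=(v_j)_{\tau\tau}+r^2|A|^2v_j,\qquad \int(w_j)_\tau^2\,d\tau\to0 .
\]
Hence they converge locally uniformly to a constant $\beta$, and
\[
v_{\tau\tau}+2v\sech^2\tau=\beta\cosh^2\tau .
\]
The growth bound forces $\beta=0$. The even solutions are then the multiples of $1-\tau\tanh\tau$, which grows linearly. Again $v\equiv0$, a contradiction.
\end{proof}

\begin{prop}\label{prop-cross}
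Let $\delta_0$ be small. If at some time a solution of \eqref{eq-flow} lies in $\cN_{\delta_0}$ and has $I=0$, then $I'>0$ at that time.
\end{prop}

\begin{proof}
We first collect some bounds. Lemma \ref{lem-unstable} and \eqref{eq-V} give $S>0$ and
\begin{equation}\label{eq-b1}
N\le Ca^{-2},\qquad N^2\le CS,\qquad \|V\|^2+\sup|\nabla H|^2\le Ca^2S .
\end{equation}
Where $r\ge a^2$ we have $|H|\le C\sqrt\Lambda$. Since $|\nabla H|\le CN\le Ca^{-2}$, this bound extends to the poles. Thus $|A|\le C/a$ everywhere, by \eqref{eq-cap} and Lemma \ref{lem-est}.

Multiplying $\Delta V=W-|A|^2V$ by $\Delta V$ and integrating gives
\[
\|\Delta V\|^2\le NS+Ca^{-2}N\|\Delta V\| .
\]
So $|\nabla V|\le C\|\Delta V\|\le CS$. Splitting again at $r=a^2$, we find that $M=\sup|V|$ satisfies
\begin{equation}\label{eq-b2}
M\le C\sqrt\Lambda\,N+Ca^2S\le Ca^2\sqrt\Lambda\,S .
\end{equation}

We now differentiate $Q$. For a time independent function $f$, the identity $\int fV=-\int\nabla f\cdot\nabla H$ implies
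\begin{equation}\label{eq-Vt}
\int fV_t=\int\nabla f\cdot(\nabla W+2VA^\circ\nabla H)-\int fHV^2 .
\end{equation}
Moreover,
\[
Q'=-2\int WV_t-2\int VA^\circ(\nabla V,\nabla V)+\int V^2\bigl(2A\cdot\nabla^2V+2V\operatorname{tr}A^3-HV|A|^2\bigr).
\]
We use \eqref{eq-Vt} with $f$ equal to $W$ at the given time. We then remove the second derivatives of $V$ from $\int V^2A\cdot\nabla^2V$ and $\int WHV^2$ by parts, using $\operatorname{div}A=\nabla H$. This gives
\begin{align*}
|Q'+2S^2|&\le C\int\Bigl(|V||A||\nabla H||\nabla W|+|V||A||\nabla V|^2+V^2|\nabla H||\nabla V|+|V|^3|A|^3\Bigr)\\
&\le C\Bigl(\frac{MS}a+\frac{MN^2}a+M^2N+\frac{M\|V\|^2}{a^3}\Bigr)\le Ca\sqrt\Lambda\,S^2 ,
\end{align*}
by \eqref{eq-b1} and \eqref{eq-b2}.

To differentiate $Z$, write $Z=\int VB$ with $B=\frac12(k_1-k_2)H_s^2$. By \eqref{eq-Vt},
\begin{align*}
Z'={}&\int\nabla B\cdot(\nabla W+2VA^\circ\nabla H)-2\int VA^\circ(\nabla H,\nabla W)\\
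&-\int V(\nabla^2V)^\circ(\nabla H,\nabla H)+O\Bigl(\int V^2|A|^2|\nabla H|^2\Bigr).
\end{align*}
We have $(k_2)_s=(k_1-k_2)\sin\theta/r$, and $r^{-1}|\nabla H|+|\nabla^2H|\le CM$ by \eqref{eq-grad}. Therefore
\[
|\nabla B|\le C\bigl(|\nabla H|^2+M/a\bigr)|\nabla H|,\qquad
\|\nabla B\|+\bigl\|V|A|\nabla H\bigr\|\le Ca\sqrt\Lambda\,S .
\]
After an integration by parts, the term containing $\nabla^2V$ is at most
\[
CN^2\sup|\nabla H|^2+CM^2N\le Ca^2\Lambda S^2 .
\]
Thus $|Z'|\le Ca\sqrt\Lambda\,S^2$.

Finally, $I=0$ gives $KD'=K^2D\le CN^2\le Ca^4S^2$. Altogether,
\[
I'\ge\bigl(4-Ca\sqrt\Lambda\bigr)S^2>0 .\qedhere
\]
\end{proof}

\section{The motion of the neck}\label{sec-motion}

In this section $\Sigma_t$ is a solution which lies in $\cN_{\delta_0}$ on a time interval. We write the inner sheet as a graph $x=u(r,t)$. We regard $u$ and $H$ as radial functions on the disk $|y|\le1/2$, equal to zero for $r<a$. Put
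\[
p(r)=\int_0^rH(\xi)\,\xi\log(r/\xi)\,d\xi .
\]
For functions of $y$, the symbol $\Delta$ denotes the flat Laplacian. Thus $\Delta p=H$ and $|p|\le Cr^2\sqrt\lambda$.

\begin{lem}\label{lem-graph}
For $a\le r\le1/2$,
\[
u=a\log\frac{2r}a+p+O\Bigl(\frac{a^3}{r^2}+a^2\Lambda^{3/2}+r^4\lambda^{3/2}\Bigr).
\]
\end{lem}

\begin{proof}
By \eqref{eq-inner}, $u_r=F(a/r+p_r)$ with $F(\zeta)=\zeta/\sqrt{1-\zeta^2}$, and $|p_r|\le C\sqrt\lambda\,(r-a)$. For $\zeta$ between $a/r$ and $a/r+p_r$ we have $1-|\zeta|\ge c(1-a/r)$. This follows from the bound on $p_r$ if $r\le5a$, and from $|\cos\theta|\le3/4$ otherwise. Since $|F'-1|\le C\zeta^2(1-\zeta^2)^{-3/2}$,
\[
|u_r-F(a/r)-p_r|\le C\sqrt\lambda\,\Bigl(\frac{a^2}r+r^3\lambda\Bigr)\Bigl(1-\frac ar\Bigr)^{-1/2}.
\]
Now integrate from $a$, and use $a\arccosh(r/a)=a\log(2r/a)+O(a^3/r^2)$.
\end{proof}

On the inner sheet $V=-u_t\sin\theta$ and $dy=\sin\theta\,d\mu$. For a smooth radial function $\varphi$ supported in $|y|<1/2$ we therefore have
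\begin{equation}\label{eq-weak}
\frac d{dt}\int u\varphi\,dy=\int\nabla H\cdot\nabla\varphi\,d\mu=\int_{r>a}\sin\theta\,H_r\varphi_r\,dy ,
\end{equation}
where the middle integral is over the inner sheet. There is no boundary term, because $H_s=0$ at the waist.

\begin{lem}\label{lem-a}
For any two times, $a(t)\le2a(t')+C|t-t'|^{1/2}$.
\end{lem}

\begin{proof}
Write $a=a(t)$ and suppose $a(t')\le a/2$. Take $\varphi\ge0$ supported in $\sqrt a<r<2\sqrt a$, with $\int\varphi\,dy=1$ and $|\varphi_r|\le Ca^{-3/2}$. On its support, Lemma \ref{lem-graph} gives
\[
u(\cdot,t)\ge\tfrac12a\Lambda-Ca\sqrt\Lambda,\qquad u(\cdot,t')\le\tfrac14a\Lambda+Ca\sqrt\Lambda .
\]
At every intermediate time, \eqref{eq-weak} is at most $C/a$ in absolute value. Hence $a^2\le C|t-t'|$.
\end{proof}

Let $G_\sigma$ be the kernel on $\R^2$ with Fourier transform $e^{-\sigma|\xi|^4}$. Then
\[
\partial_\sigma G_\sigma=-\Delta^2G_\sigma,\qquad \int G_\sigma\,dy=1,\qquad \int|y|^2G_\sigma\,dy=0 .
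\]
Fix a smooth cutoff $\chi(r)$ which equals $1$ for $r\le1/4$ and vanishes for $r\ge1/3$. For $0\le j\le4$ set
\[
U_j(t,\sigma)=\int\chi u\,\Delta^jG_\sigma\,dy,\quad
z_j(t,\sigma)=\int\chi H\,\Delta^jG_\sigma\,dy,\quad
g_j(\sigma)=2\pi\Delta^jG_\sigma(0).
\]
If $\sigma=R^4$, then $g_j$ is a constant multiple of $R^{-2-2j}$. In particular $g_1=-1/(4\sigma)$ is negative.

\begin{lem}\label{lem-lin}
Let $\sigma=R^4$, with $R$ small and $a\le3R^{5/3}$. Then, for $j\le3$,
\begin{align}
\partial_tU_j&=-z_{j+1}+O(R^{-3/2-2j}),\label{eq-L1}\\
U_{j+1}&=z_j+a\,g_j+O(R^{1/2-2j}),\label{eq-L2}\\
U_0&=a\log\frac{\gamma R}a-\int_0^\sigma z_1(t,\sigma')\,d\sigma'+O(R^{5/2}),\label{eq-L3}
\end{align}
where $\gamma>0$ is an absolute constant. Moreover,
\begin{equation}\label{eq-L4}
|z_1(t,\sigma)|\le CR^{-2},\qquad \int_0^\sigma|z_1(t,\sigma')|\,d\sigma'\le CR^2 .
\end{equation}
\end{lem}

\begin{proof}
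Since $G_1$ is a Schwartz function, the terms produced by the cutoff are smaller than any power of $R$. We omit them.

Apply \eqref{eq-weak} to $\varphi=\chi\Delta^jG_\sigma$. We have
\[
|\varphi_r|\le CrR^{-4-2j}(1+r/R)^{-10},\qquad 1-\sin\theta\le\cos^2\theta\le C(a^2/r^2+r^2\lambda).
\]
Replacing $\sin\theta$ by $1$ in \eqref{eq-weak} therefore costs at most
\[
\int\cos^2\theta\,|\nabla H||\varphi_r|\,d\mu\le CR^{-4-2j}\bigl(a^2\sqrt\Lambda+R^4|\log R|\bigr)\le CR^{-3/2-2j}.
\]
We then integrate by parts. The boundary term $2\pi aH(a)\varphi_r(a)$ obeys the same bound, and \eqref{eq-L1} follows.

By Lemma \ref{lem-graph}, replacing $u$ by $a\log(2r/a)+p$ on the whole disk changes $U_j$ by at most
\[
CR^{-2j}\bigl(a^3\Lambda R^{-2}+a^2\Lambda^{3/2}+R^3\bigr)\le CR^{5/2-2j}.
\]
The Laplacian of the new function is $H$ plus a mass $2\pi a$ at the origin. This gives \eqref{eq-L2}. It also gives \eqref{eq-L3}, because $\int\chi pG_\sigma\,dy$ tends to $0$ as $\sigma\to0$ and has $\sigma$-derivative $-z_1$.

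Finally, an integration by parts and the Cauchy--Schwarz inequality on the inner sheet give, for all $\sigma'\le\sigma$,
\[
|z_1(t,\sigma')|\le\frac C{\sqrt{\sigma'}}+\frac{Ca^2\sqrt\Lambda}{\sigma'+a^4}.
\]
This implies \eqref{eq-L4}.
\end{proof}

We will apply the lemma along backward kernels. By Lemma \ref{lem-a}, for small $R$ and $t\le t_0$,
\begin{equation}\label{eq-scale}
a(t_0)^{12/5}+t_0-t\le R^4\qquad\text{implies}\qquad a(t)\le3R^{5/3}.
\end{equation}
Let $\sigma\ge a(t_0)^{12/5}$ and $R^4=\sigma+t_0-t$. Since $\partial_\sigma U_j=-U_{j+2}$, equations \eqref{eq-L1} and \eqref{eq-L2} yield, for $j\le2$,
\begin{equation}\label{eq-duh}
\frac d{dt}\,U_j(t,R^4)=a(t)\,g_{j+1}(R^4)+O(R^{-3/2-2j}).
\end{equation}

\section{The existence of a singular solution}\label{sec-sing}

We rely on two known results. First, every smooth closed immersed surface has a unique maximal smooth evolution under \eqref{eq-flow}. On compact time intervals this evolution depends continuously on the initial surface in the smooth topology \cite{EMS}. By uniqueness, symmetric spheres remain symmetric. The second result is the lifespan theorem \cite{MWW,W1}.

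\begin{thm}[McCoy, Wheeler, Williams]\label{thm-life}
There are absolute constants $\e_0,c_0>0$ with the following property. If a smooth closed immersed surface in $\R^3$ has $\int|A|^2\le\e_0$ in every ball of radius $\varrho$, then its evolution under \eqref{eq-flow} is smooth for a time at least $c_0\varrho^4$.
\end{thm}

To define the initial surfaces we fix two functions. The first is a smooth radial function $\phi\le0$ on $\R^2$, not identically zero, supported in an annulus on which $G_1>0$. Thus $\int\phi\,G_1\,dy<0$.

The second lives on the catenoid $r=\cosh\tau$. Choose an even function $v_0\in C_c^\infty(\R)$ with
\begin{equation}\label{eq-v0}
\int\bigl((v_0)_\tau^2-2v_0^2\sech^2\tau\bigr)d\tau<0,\qquad \int v_0\cosh^2\tau\,d\tau=0 .
\end{equation}
A wide cutoff of the constant $1$ satisfies the first condition. The second is then arranged by subtracting an exponentially small bump far out. By \eqref{eq-six}, $\int v_0\sech^2\tau\,d\tau\ne0$.

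The equation $\eta_{\tau\tau}=v_0\cosh^2\tau$ has an even, compactly supported solution. We regard it as a smooth function $\eta(r)$ of $r=\cosh\tau$, and put $\psi(r)=\int_1^r\eta(\xi)\xi\,d\xi$.

For small $\e>0$ and $\alpha\in[-1,1]$, set
\[
\rho=\e^4,\qquad a_0=\e^{19/2},\qquad w=r^2+\omega,
\]
where
\[
\omega(r)=\e\rho\,r\,\phi'(r/\rho)+\chi(r)\bigl(a_0-a_0^2+\alpha\e a_0^2\,\psi(r/a_0)\bigr).
\]
Let $\Sigma^\alpha$ be the symmetric sphere whose inner sheet satisfies $r\cos\theta=w(r)$ for $a_0\le r\le1/2$. Near $r=1/2$ this sheet is part of a unit sphere, and we close it up with the rest of that sphere. On the inner sheet,
\begin{equation}\label{eq-H0}
H=\frac{w'}r=2+\e(\Delta\phi)(r/\rho)+\alpha\e\,\eta(r/a_0)+O(a_0),
\end{equation}
and the last term is supported in $r\ge1/4$.

The surface is smooth at the waist, since its profile solves \eqref{eq-ode} with this smooth function $H(r)$. It is embedded, since $0<w<r$ for $a_0<r\le1/2$. It depends smoothly on $\alpha$. From now on, constants are independent of $\e$ and $\alpha$.

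\begin{lem}\label{lem-data}
For small $\e$, the surfaces $\Sigma^\alpha$ lie in $\cN_{C\e}$ and satisfy $|H-2|\le C\e$ and $\frac14\int H^2<8\pi$. On $\Sigma^1$ and $\Sigma^{-1}$ we have $I>0$, and the values of $b$ on these two surfaces have opposite signs.
\end{lem}

\begin{proof}
Formula \eqref{eq-H0} gives $|H-2|\le C\e$ and $D\le C\e^2$. The Willmore energy of an inner sheet is
\[
2\pi\int_{a_0}^{1/2}\frac{w'^2\,dr}{4\sqrt{r^2-w^2}} .
\]
The part $r\le2a_0$ contributes $O(a_0^2)$. For $r\ge2a_0$ the integrand equals
\[
\frac r{\sqrt{1-r^2}}+\Bigl(\frac\omega{\sqrt{1-r^2}}\Bigr)'+O\Bigl(\frac{\omega^2+\omega'^2}r\Bigr),
\]
and the first term is the integrand of the unit sphere. Hence
\[
\frac14\int H^2=8\pi-4\pi a_0+O\bigl(a_0^2|\log a_0|+\e^2\rho^2\bigr)<8\pi .
\]
In particular $|\Sigma^\alpha|<9\pi$, so $\Sigma^\alpha\in\cN_{C\e}$.

Let $\alpha=\pm1$ and $\e\to0$. On the support of $\eta(r/a_0)$, the function $a_0^2\e^{-1}V$ converges smoothly to $\pm v_0$. The rest of $V$ is supported where $r$ is comparable to $\rho$ or to $1$, and there $|V|+r|\nabla V|\le C\e\rho^{-2}$. Also $|Z|\le C\e^3a_0^{-3}$. By \eqref{eq-v0}, $a_0^4\e^{-2}I$ has a positive limit. Moreover $a_0^2\e^{-1}b\to\pm\int v_0\sech^2\tau\,d\tau\ne0$.
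\end{proof}

Let $\Sigma^\alpha_t$, $0\le t<T_\alpha$, be the maximal solution starting at $\Sigma^\alpha$.

\begin{lem}\label{lem-collide}
Let $\e$ be small and $t_1\le T_\alpha$. If $I<0$ on $[0,t_1)$, then $t_1\le\rho^4$, and $\Sigma_t^\alpha\in\cN_{C\e}$ for $t<t_1$.
\end{lem}

\begin{proof}
Consider times $t<t_1$ with $t\le\rho^4$. Since $D'<KD$, we have $D\le C\e^2$. By \eqref{eq-area}, the area decreases by at most $C\e^2$.

As long as the solution lies in $\cN_{\delta_0}$, Lemma \ref{lem-a} gives $a\le2a_0+C\rho^2$, and \eqref{eq-log} gives $\|H-\bar H\|\le C\e$. Minkowski's formula then reads
\[
2|\Sigma^\alpha_t|=\int H\,X\cdot\nu=3\bar H\operatorname{Vol}+O(\e).
\]
The volume is constant and bounded below, so comparison with $t=0$ gives $\bar H=2+O(\e)$. Hence the solution lies in $\cN_{C\e}$. By continuity, this holds at all the times considered.

Suppose now that $t_1>\rho^4$. Since $a_0^{12/5}<\rho^4$, there is $t_0\in(0,\rho^4)$ such that
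\[
t_0+\sigma=\rho^4,\qquad \sigma=a(t_0)^{12/5}.
\]
At time $t_0$ we apply \eqref{eq-L3} and \eqref{eq-L4} with $R=a^{3/5}$ and obtain
\[
U_0(t_0,\sigma)=\tfrac25a\Lambda+O(a)>0 .
\]
Since $g_1<0$, integrating \eqref{eq-duh} with $j=0$ gives
\[
0<U_0(t_0,\sigma)\le U_0(0,\rho^4)+C\rho^{5/2}.
\]
On the other hand, Lemma \ref{lem-graph} and \eqref{eq-H0} show that
\[
u(r,0)=\tfrac12r^2+\e\rho^2\phi(r/\rho)+O\bigl(a_0|\log a_0|+r^3\bigr).
\]
The second moment of $G_{\rho^4}$ vanishes, so we arrive at
\[
0<\e^9\int\phi\,G_1\,dy+O\bigl(\e^{19/2}|\log\e|\bigr).
\]
For small $\e$ the right side is negative. This contradiction proves $t_1\le\rho^4$.
\end{proof}

\begin{prop}\label{prop-sing}
For small $\e$ there is $\alpha\in(-1,1)$ such that $T_\alpha\le\rho^4$, $\Sigma_t^\alpha\in\cN_{C\e}$ for all $t<T_\alpha$, and $a(t)\to0$ as $t\to T_\alpha$.
\end{prop}

\begin{proof}
Say that $\alpha$ \emph{exits} if $I\ge0$ at some time in $[0,T_\alpha)$, and let $t_\alpha$ be the first such time. By Lemmas \ref{lem-data} and \ref{lem-collide}, the solution lies in $\cN_{C\e}$ at time $t_\alpha$. So $b(t_\alpha)\ne0$, by Lemma \ref{lem-unstable}. Let $E_\pm$ be the set of exiting parameters with $\pm b(t_\alpha)>0$. These two sets are disjoint, and by Lemma \ref{lem-data} each contains an endpoint of $[-1,1]$.

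They are also relatively open. Indeed, at time $t_\alpha$ either $I>0$, or $I=0$ and $I'>0$ by Proposition \ref{prop-cross}. In both cases $I>0$ just after $t_\alpha$, while $I<0$ before $t_\alpha$. By continuous dependence, nearby parameters exit at nearby times, and with the same sign of $b$.

Since $[-1,1]$ is connected, some $\alpha$ does not exit. For this $\alpha$, Lemma \ref{lem-collide} gives the first two assertions.

Suppose that $a(t_j)$ were bounded below along a sequence $t_j\to T_\alpha$. By Lemma \ref{lem-est}, $\int|A|^4$ would be bounded at these times. The profile has bounded length, so the area in a ball of radius $\varrho$ is at most $C\varrho$. Theorem \ref{thm-life} would then apply at all the times $t_j$ with the same $\varrho$, and the solution would extend past $T_\alpha$. This is impossible.
\end{proof}

\section{Embeddedness and the rate of pinching}\label{sec-emb}

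Fix the solution of Proposition \ref{prop-sing} and write $T=T_\alpha$. The bound $|H-2|\le C\e\sqrt\lambda$ does not determine the sign of $H$ at very small radii. Hence it does not yet prevent the two inner sheets from crossing. We remove the logarithm in two steps.

Write $\ell=\log(1/R)$. For $k=0,1$, consider the estimate
\begin{equation}\label{eq-k}
|z_1(t,R^4)|\le CR^{-2}\ell^{-k}\qquad\text{for } t<T,\quad a(t)^{3/5}\le R\le4^{-k}\e .
\end{equation}
By \eqref{eq-L4}, it holds for $k=0$.

\begin{lem}\label{lem-mod}
Assume \eqref{eq-k}. If $t\le t_0<T$, $a(t_0)^{12/5}+t_0-t\le R^4$ and $2R\le4^{-k}\e$, then
\[
|a(t)-a(t_0)|\le C\ell^{-1}\bigl(R^2\ell^{-k}+a(t_0)^{6/5}\bigr).
\]
\end{lem}

\begin{proof}
Put $\sigma=(2R)^4$. By \eqref{eq-scale}, $a^{3/5}\le2R$ on $[t,t_0]$. So \eqref{eq-L1} and \eqref{eq-k} give
\[
|U_0(t,\sigma)-U_0(t_0,\sigma)|\le CR^2\ell^{-k}.
\]
At each of the two times, we split the integral in \eqref{eq-L3} at $a^{12/5}$. Using \eqref{eq-L4} below that value and \eqref{eq-k} above it, we get
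\[
\int_0^\sigma|z_1|\,d\sigma'\le Ca^{6/5}+CR^2\ell^{-k}.
\]
Lemma \ref{lem-a} gives $a(t)^{6/5}\le Ca(t_0)^{6/5}+CR^{12/5}$. Finally, the function $a\mapsto a\log(2\gamma R/a)$ has derivative at least $c\ell$ for $a\le3R^{5/3}$. The lemma now follows from \eqref{eq-L3}.
\end{proof}

\begin{lem}\label{lem-H}
If $\e$ is small, then at every time $H\ge1$ on the part $r\ge a^{3/5}$ of the inner sheet.
\end{lem}

\begin{proof}
Fix $t_0<T$ and $\sigma$ with $a(t_0)^{12/5}\le\sigma\le(\e/4)^4$. For $0\le t\le t_0$ put
\[
R(t)^4=\sigma+t_0-t,\qquad m(t)=R^{-2}|a(t)-a(t_0)|+R^{1/2}.
\]
For $j=0,1$ consider
\[
Y_j(t)=U_{j+1}(t,R^4)-a(t_0)\,g_j(R^4).
\]
By \eqref{eq-L2}, $Y_j=z_j(t,R^4)+O(mR^{-2j})$. By \eqref{eq-duh} and $\partial_\sigma g_j=-g_{j+2}$, we have $|Y_j'|\le CmR^{-4-2j}$. Therefore
\begin{equation}\label{eq-z}
|z_j(t_0,\sigma)-z_j(0,\sigma+t_0)|\le C\max_{t\in\{0,t_0\}}\frac m{R^{2j}}+C\int_{R(t_0)}^{R(0)}\frac m{R^{2j}}\,\frac{dR}R .
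\end{equation}
The initial terms are read off from \eqref{eq-H0}. With $R=R(0)$, we have $a_0\le3R^{5/3}$ and $\e=\rho^{1/4}$, so
\begin{gather*}
z_0(0,R^4)=2+O(\e),\\
|z_1(0,R^4)|\le C\e\min(R^{-2},\rho^{-2})+Ca_0^2R^{-4}+C\le CR^{-7/4}.
\end{gather*}

Lemma \ref{lem-mod} with $k=0$ gives $m\le C/\ell$. Inserting this in \eqref{eq-z} with $j=1$ proves \eqref{eq-k} for $k=1$.

Now take $\sigma=r^4$ with $a(t_0)^{3/5}\le r\le\rho$, so that $r\le R\le2\rho$. Lemma \ref{lem-mod} with $k=1$ gives
\[
m\le C\ell^{-2}+C\ell^{-1}r^2/R^2 .
\]
Hence \eqref{eq-z} with $j=0$ yields $z_0(t_0,r^4)=2+O(1/|\log\rho|)$. By \eqref{eq-osc}, we also have $z_0(t_0,r^4)=H(r,t_0)+O(\e)$. This proves the lemma for $r\le\rho$. For $r\ge\rho$ it follows from $|H-2|\le C\e\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take the solution of Proposition \ref{prop-sing}, with $\e$ small in terms of $\kappa$. That proposition and Lemma \ref{lem-data} give the conditions on $\Sigma_0$, assertion (i), and the integral bound in (ii).

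By \eqref{eq-inner} and Lemma \ref{lem-H}, on the inner sheet
\[
r\cos\theta\ge a-Ca^{6/5}\sqrt\Lambda>0 .
\]
Thus $x$ increases strictly along the inner sheet. It also increases strictly along the belt, by a total of $\sqrt3+O(\e)$. The cap is a graph over the disk $r\le1/2$, on which $x_s\ge-C\e$. It therefore misses the inner sheet and meets the belt only along their common boundary. So this half of $\Sigma_t$ is embedded and lies in $x>0$, except at the waist. This proves (ii).

For (iii), apply Lemma \ref{lem-mod} with $k=0$ and $R^4=a(t_0)^{12/5}+t_0-t$, and let $t_0\to T$. Since $a(t_0)\to0$, we obtain $a(t)\le C\sqrt{T-t}/|\log(T-t)|$. The convergence to the catenoid is \eqref{eq-cat}, because the belts and caps stay at a definite distance from the origin.
\end{proof}

\begin{thebibliography}{MWW}

\bibitem[AN]{AN} Agmon, S., Nirenberg, L., {\em Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}; Comm. Pure Appl. Math. 20 (1967), 207--229.

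\bibitem[BBW]{BBW} Bernoff, A.J., Bertozzi, A.L., Witelski, T.P., {\em Axisymmetric surface diffusion: dynamics and stability of self-similar pinchoff}; J. Statist. Phys. 93 (1998), 725--776.

\bibitem[Bl]{Bl} Blatt, S., {\em A singular example for the Willmore flow}; Analysis (Munich) 29 (2009), 407--430.

\bibitem[Ch]{Ch} Chou, K.-S., {\em A blow-up criterion for the curve shortening flow by surface diffusion}; Hokkaido Math. J. 32 (2003), 1--19.

\bibitem[DHS]{DHS} Daskalopoulos, P., Hamilton, R., Sesum, N., {\em Classification of compact ancient solutions to the curve shortening flow}; J. Differential Geom. 84 (2010), 455--464.

\bibitem[EMS]{EMS} Escher, J., Mayer, U.F., Simonett, G., {\em The surface diffusion flow for immersed hypersurfaces}; SIAM J. Math. Anal. 29 (1998), 1419--1433.

\bibitem[GI]{GI} Giga, Y., Ito, K., {\em On pinching of curves moved by surface diffusion}; Commun. Appl. Anal. 2 (1998), 393--405.

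\bibitem[KS]{KS} Kuwert, E., Sch\"atzle, R., {\em Removability of point singularities of Willmore surfaces}; Ann. of Math. 160 (2004), 315--357.

\bibitem[LS]{LS} LeCrone, J., Simonett, G., {\em On well-posedness, stability, and bifurcation for the axisymmetric surface diffusion flow}; SIAM J. Math. Anal. 45 (2013), 2834--2869.

\bibitem[MS]{MS} Mayer, U.F., Simonett, G., {\em Self-intersections for the surface diffusion and the volume-preserving mean curvature flow}; Differential Integral Equations 13 (2000), 1189--1199.

\bibitem[MWW]{MWW} McCoy, J., Wheeler, G., Williams, G., {\em Lifespan theorem for constrained surface diffusion flows}; Math. Z. 269 (2011), 147--178.

\bibitem[Mu]{Mu} Mullins, W.W., {\em Theory of thermal grooving}; J. Appl. Phys. 28 (1957), 333--339.

\bibitem[NM]{NM} Nichols, F.A., Mullins, W.W., {\em Morphological changes of a surface of revolution due to capillarity-induced surface diffusion}; J. Appl. Phys. 36 (1965), 1826--1835.

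\bibitem[Ve]{Ve} Vel\'azquez, J.J.L., {\em Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}; Ann. Scuola Norm. Sup. Pisa Cl. Sci. 21 (1994), 595--628.

\bibitem[Wa]{Wa} Wa\.zewski, T., {\em Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires}; Ann. Soc. Polon. Math. 20 (1947), 279--313.

\bibitem[W1]{W1} Wheeler, G., {\em Surface diffusion flow near spheres}; Calc. Var. Partial Differential Equations 44 (2012), 131--151.

\bibitem[W2]{W2} Wheeler, G., {\em On the curve diffusion flow of closed plane curves}; Ann. Mat. Pura Appl. 192 (2013), 931--950.

\end{thebibliography}

\end{document}
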